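\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\def\NN{\mathbb{N}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\dd{\,\mathrm{d}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Moment functionals of compact homogeneous spaces]{\bf An intrinsic characterization of the moment functionals of compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{moment problem, flat extension, growth condition, Poincar\'e inequality, cocompact lattice, automorphic bootstrap}

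\begin{document}
\begin{abstract}
We study positive functionals on a commutative real algebra that are invariant under the Lie algebra of a connected Lie group~$G$, when the algebra is generated by Laplace eigenvectors and their derivatives. We prove that such a functional is integration over finitely many compact homogeneous spaces of~$G$ if and only if it satisfies, up to finite rank, a Poincar\'e inequality with a constant above the bottom of the spectrum of~$L^2(G)$. No bound on the growth of the moments is assumed, and for flat data the moments of order at most four suffice. At the threshold itself a representing measure may fail to exist. For every semisimple group it follows that all solutions of the automorphic bootstrap equations with discrete spectrum come from compact quotients. Adve proved this for $\PSL_2(\RR)$ and asked about other groups; the case of hyperbolic $3$--orbifolds is a problem of Bonifacio, Maz\'a\v{c} and Pal. We also characterize, by finite systems of moment inequalities, the representations that occur on a compact quotient with a given spectral gap above the threshold.
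\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital commutative $\RR$--algebra, possibly infinitely generated, and let $X(A)$ be its space of real characters with the topology of pointwise convergence. We write $\hat a(\alpha):=\alpha(a)$. For a subspace $V\subseteq A$, let $V^k$ be the span of all products of $k$ elements of~$V$. A linear functional $L\colon V^{2q}\to\RR$ is called \emph{positive} if $L(f^2)\geq0$ for all $f\in V^q$. The following is the full moment problem if $V=A$, and a truncated one otherwise.

\begin{ques}\label{MP}
Suppose that $V$ contains $1$ and generates $A$, and let $L\colon V^4\to\RR$ be positive with $L(1)=1$. Is there a Radon measure $\nu$ on $X(A)$ such that
$$
L(a)=\int\hat a\dd\nu\qquad\text{for all }a\in V^4,
$$
and what is its support?
\end{ques}

\noindent
Such a $\nu$ is a \emph{representing Radon measure} for $L$. For $V=A$, Infusino, Kuhlmann, Kuna and Michalski \cite[Theorem~1.2]{IKKM} proved that there is one with compact support exactly when
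\begin{equation}\label{growth}
p_L(a):=\sup_{k\in\NN}L(a^{2k})^{1/(2k)}<\infty\qquad\text{for all }a\in A.
\end{equation}
The representing Radon measure is then unique, and its support consists of the characters with $|\alpha|\leq p_L$. If $V$ is the space of affine polynomials in finitely many variables, the theorem of Curto and Fialkow \cite{CF} provides a measure whenever $L$ is \emph{flat}, that is,
$$
\inf_{v\in V}L((f-v)^2)=0\qquad\text{for all }f\in V^2.
$$
Flatness is not sufficient when $V$ is infinite dimensional. It holds trivially for $V=A$, and already $\RR[x,y]$ carries positive functionals without a representing measure \cite{BCJ,Sch}. On the other hand, \eqref{growth} cannot be tested when only a few moments are known. We show that, in the presence of a symmetry, one quadratic inequality implies the growth condition and determines the geometry of the support.\par\medskip

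\noindent
Fix a connected Lie group $G$ with Lie algebra $\g$, a maximal compact subgroup~$K$, and a basis $X_1,\dots,X_n$ of $\g$ that is orthonormal for an $\Ad(K)$--invariant inner product. Put $\Delta:=-\sum_iX_i^2$ and
$$
\lambda_0(G):=\inf\Big\{\int_G\varphi\,\Delta\varphi\dd g:\ \varphi\in C_c^\infty(G),\ \int_G\varphi^2\dd g=1\Big\},
$$
where $\mathrm{d}g$ is a left Haar measure and $(X\varphi)(g):=\frac{\mathrm d}{\mathrm dt}\varphi(\exp(-tX)g)|_{t=0}$. For instance, $\lambda_0(G)=0$ for $G=\RR^d$, and $\lambda_0(G)=(d-1)^2/4$ for the orientation preserving isometry group of hyperbolic $d$--space with the usual normalization.

Assume that $A$ is a $(\g,K)$--module on which $\g$ acts by derivations and $K$ by automorphisms. The group $G$ itself is not assumed to act. By an \emph{eigenvector} we mean an eigenvector of $\Delta$, and the \emph{derivatives} of $a$ are the elements $X_{i_1}\cdots X_{i_k}a$ with $k\geq0$. We treat a full and a truncated case together:
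\begin{enumerate}
\item[(F)] $V=A$, and $A$ is generated by derivatives of eigenvectors.
\item[(T)] $A=S(U)$ is the symmetric algebra of a $(\g,K)$--module $U$ spanned by derivatives of eigenvectors, and $V=\RR\oplus U$.
\end{enumerate}
We call $L$ \emph{invariant} if $L\circ X=0$ for all $X\in\g$. We call $L$ \emph{geometric} if there are a compact manifold
\begin{equation}\label{Y}
Y=G/\Gamma_1\sqcup\dots\sqcup G/\Gamma_r\qquad(\Gamma_j\subseteq G\text{ closed subgroups}),
\end{equation}
a $G$--invariant probability measure $\nu$ on $Y$ with full support, and a $(\g,K)$--equivariant homomorphism $\Phi\colon A\to C^\infty(Y)$ whose image separates points, such that $L(a)=\int\Phi(a)\dd\nu$ for $a\in V^4$. Evaluation then embeds $Y$ into $X(A)$.

\begin{thm}\label{main}
In either of the cases \textup{(F)} and \textup{(T)}, let $L\colon V^4\to\RR$ be positive, flat and invariant with $L(1)=1$. Then $L$ is geometric if and only if there are $\Lambda>\lambda_0(G)$ and $e_1,\dots,e_m\in V$ such that
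\begin{equation}\label{P}
\Lambda\,L(a^2)\leq L(a\,\Delta a)+\sum_{j=1}^mL(e_ja)^2\qquad\text{for all $K$--invariant }a\in V.
\end{equation}
When this holds, $\nu$ is the only representing Radon measure for $L$, and its support is the manifold \eqref{Y}.
\end{thm}

\noindent
For the trivial group, \eqref{P} says that the moment matrix has finite rank, and case (T) is the flat extension theorem in degree four. The threshold is sharp: for $G=\PSL_2(\RR)$ and $\Lambda=\lambda_0(G)=1/4$ there need not be any representing measure (Example~\ref{sharp}). The general criteria for truncated problems in infinitely many variables in \cite{CGIK,KLS} require positivity on all non-negative polynomials, whereas Theorem~\ref{main} only requires it on squares. Equivariant moment problems in finitely many variables were studied in \cite{CKS}.

The closest earlier result comes from spectral geometry. Triple products of automorphic forms satisfy a system of \emph{bootstrap equations}, which gives nearly sharp bounds on Laplace eigenvalues of hyperbolic manifolds \cite{Bon,BMP,KMP}. Adve \cite{Adve} proved that for $G=\PSL_2(\RR)$ every non-trivial solution with discrete spectrum comes from a cocompact lattice. His estimates rely on the structure of the irreducible representations of that group. He asks whether the theorem holds for other semisimple groups, and notes that the case $\PSL_2(\CC)$ would solve \cite[Open Problem~8.1]{BMP}; see \cite[Section~1.2]{Adve}. A solution of the bootstrap equations is a flat functional of type (T), and Theorem~\ref{main} answers the question affirmatively (Theorem~\ref{boot}). It also strengthens the result for $\PSL_2(\RR)$. It is enough that finitely many Laplace eigenvalues lie below $1/4+\varepsilon$, and discreteness of the spectrum follows.

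Theorem~\ref{main} is proved in Section~\ref{sec:main}. In Section~\ref{sec:inv}, a sum of squares form of the Bochner inequality shows that $G$ preserves the closed cone generated by the squares. In Section~\ref{sec:spec} we show that smoothed elements of this cone have small Rayleigh quotient. This step adapts the test functions of Cheng \cite{Cheng} and of the Alon--Boppana bound \cite{Nilli}, as well as Wiener's majorization argument (see \cite{Shapiro}). Sections~\ref{sec:growth} and~\ref{sec:supp} deduce the growth condition and identify the support. The plan of first bounding the multiplication operators and then proving that their joint spectrum is homogeneous is due to Adve, but the estimates used here are different. Section~\ref{sec:auto} contains the bootstrap equations, a criterion that involves a single irreducible representation (Theorem~\ref{finite}), and the example at the threshold.

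\section{Preliminaries}

All vector spaces are real. A \emph{$(\g,K)$--module} is a $\g$--module with a locally finite continuous action of $K$, whose differential is the restriction of the $\g$--action, and which satisfies $kXk^{-1}=\Ad(k)X$. We shall use that $K$ is connected and $G/K$ is contractible. In particular, $\g$--submodules are $K$--stable. The operator $\Delta$ commutes with $K$, and a superscript $K$ denotes $K$--invariant vectors.

For a word $I=(i_1,\dots,i_k)$ put $|I|:=k$ and $X_I:=X_{i_1}\cdots X_{i_k}$. A vector $v$ is \emph{analytic} for a seminorm $p$ if there is $C$ with $p(X_Iv)\leq C^{|I|+1}|I|!$ for all $I$.\par\medskip

\noindent
Let $U\subseteq A$ be a subspace, $q\in\{1,2,4,8,\dots\}$, and $L$ positive on $U^{2q}$. Applying $L(ff')^2\leq L(f^2)L(f'^2)$ repeatedly to elements $f,f'\in U^q$ gives
\begin{equation}\label{holder}
|L(a_1\cdots a_{2q})|\leq\prod_{j=1}^{2q}L(a_j^{2q})^{1/(2q)}\qquad(a_j\in U).
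\end{equation}
If $L$ is positive on $V^4$, we write $\ip{f}{f'}:=L(ff')$ and $\|f\|:=\ip ff^{1/2}$ on $V^2$, and $\|v\|_4:=\|v^2\|^{1/2}$ on $V$. Then
\begin{equation}\label{prod}
\|vw\|\leq\|v\|_4\|w\|_4\qquad(v,w\in V),
\end{equation}
and expanding $(v+w)^2$ shows that $\|\cdot\|_4$ is a seminorm, as in \cite[Remark~3.2]{IKKM}.\par\medskip

\noindent
Let $\pi$ be a strongly continuous orthogonal representation of $G$ on a Hilbert space~$H$. The smooth vectors form a Fr\'echet space $H^\infty$ with the seminorms $\|X_Ih\|$. For $\varphi\in C_c^\infty(G)$, the operator $\pi(\varphi):=\int\varphi(g)\pi(g)\dd g$ maps $H$ continuously into $H^\infty$. It satisfies $X\pi(\varphi)=\pi(X\varphi)$, and its adjoint is $\pi(\varphi^*)$ for some $\varphi^*\in C_c^\infty(G)$. By the Dixmier--Malliavin theorem \cite{DM},
\begin{equation}\label{DM}
H^\infty=\mathrm{span}\{\pi(\varphi)h:\varphi\in C_c^\infty(G),\ h\in H\}.
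\end{equation}

\begin{lem}\label{integrate}
Let $D$ be a $(\g,K)$--module with a positive semidefinite symmetric bilinear form for which $\g$ acts skew-symmetrically. Assume that all elements of $D$ are analytic for the associated seminorm, and let $H$ be the Hausdorff completion.
\begin{enumerate}[(i)]
\item There is an orthogonal representation $\pi$ of $G$ on $H$ such that $D$ maps $(\g,K)$--equivariantly into $H^\infty$.
\item If a submodule $E\subseteq D$ is dense in $H$, then $E$ is dense in $H^\infty$ and $E^K$ is dense in $(H^\infty)^K$.
\end{enumerate}
\end{lem}
\begin{proof}
The null space of the form is a submodule, so we may assume $D\subseteq H$.

(i) By \cite[Theorem~1]{FSSS}, a representation of $\g$ by skew-symmetric operators on a dense invariant domain of analytic vectors integrates to a unitary representation $\pi$ of the universal cover $\tilde G$. We apply this to the complexification. Each $X\in\g$ is essentially skew-adjoint on $D$ by Nelson's theorem \cite{Nel}, so $\pi$ preserves the real space $H$. Since $G/K$ is simply connected, the preimage $\tilde K$ of $K$ in $\tilde G$ is connected. Hence $\tilde K$ acts on each finite dimensional $K$--stable subspace of $D$ through the given action of $K$. The kernel of $\tilde G\to G$ lies in $\tilde K$ and therefore acts trivially.

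(ii) Let $\eta$ be a continuous linear functional on $H^\infty$ that vanishes on $E$. It is a finite sum $\eta(h)=\sum_I\ip{X_Ih}{h_I}$ with $h_I\in H$. For $v\in E$ we have $\pi(\exp X)v=\sum_kX^kv/k!$ for small $X\in\g$, and $g\mapsto\pi(g)v$ is real analytic. Since $X_I\pi(g)v=\pi(g)(\Ad(g^{-1})X_I)v$, the function $g\mapsto\eta(\pi(g)v)$ is real analytic as well. Its derivatives at the identity are $\eta(X_Iv)=0$, so it vanishes on $G$. Thus $\eta\circ\pi(\varphi)$ vanishes on $E$, and by continuity on $H$. By \eqref{DM}, $\eta=0$. This proves the first claim, and averaging over $K$ gives the second.
\end{proof}

\begin{lem}\label{bump}
For each $\lambda>\lambda_0(G)$ there is a left $K$--invariant $b\in C_c^\infty(G)$ with $b\geq0$, $\int b\dd g=1$ and $\Delta b\leq\lambda b$.
\end{lem}
\begin{proof}
The $X_i$ form a frame on $G$ and are skew-symmetric in $L^2(G)$. Choose a relatively compact open set $\Omega$ whose lowest Dirichlet eigenvalue $\lambda'$ is less than~$\lambda$. Let $0\neq u\in H_0^1(\Omega)$ be a non-negative minimizer of the Rayleigh quotient, extended by zero. The form $Q(v,w):=\int(\sum_iX_iv\,X_iw-\lambda'vw)\dd g$ is non-negative on $H_0^1(\Omega)$, and $Q(u,u)=0$.

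Let $0\leq\varphi\in C_c^\infty(G)$ and $t>0$. The positive part of $u-t\varphi$ lies in $H^1_0(\Omega)$, and its negative part is at most $t\varphi$. Hence $Q(u-t\varphi,u-t\varphi)\geq-\lambda't^2\int\varphi^2\dd g$. Letting $t\to0$ gives $Q(u,\varphi)\leq0$. So $\Delta u\leq\lambda u$ on $G$ in the sense of distributions.

This inequality is preserved by right translations and by left translations from~$K$. To obtain $b$, convolve $u$ on the right with a non-zero, non-negative test function, average over $K$ on the left, and normalize.
\end{proof}

\section{Main results}\label{sec:main}

We first deduce Theorem~\ref{main} from Propositions~\ref{bounded} and~\ref{support}. These are proved in the subsections that follow.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume \eqref{P}, and let $H$ be the Hausdorff completion of $V^2$. Proposition~\ref{bounded} gives a homomorphism $M$ from $A$ to an algebra of bounded self-adjoint operators on $H$, with $M(v)w=vw$ for $v,w\in V$. The functional
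$$
\tilde L(a):=\ip{M(a)1}{1}\qquad(a\in A)
$$
is positive. It extends $L$, because $\tilde L(uvwz)=\ip{uv}{wz}$ for $u,v,w,z\in V$. It satisfies \eqref{growth}, because $p_{\tilde L}(a)\leq\|M(a)\|$. By \cite[Theorem~1.2]{IKKM}, $\tilde L$ has a unique representing Radon measure $\nu$, and $Y:=\supp(\nu)$ is compact. Proposition~\ref{support} shows that $L$ is geometric, with $\Phi(a)=\hat a|_Y$.

Let $\mu$ be any representing Radon measure for $L$. The map $f\mapsto\hat f$ extends to an isometric embedding of $H$ into $L^2(\mu)$. By flatness, each $h\in H$ is the limit of a sequence from $V$, both in $L^2(\mu)$ and almost everywhere. Hence $M(v)h=\hat vh$ for $v\in V$. By induction, $M(a)1=\hat a$ for all $a\in A$. So $\mu$ represents $\tilde L$, and $\mu=\nu$.

Conversely, let $L$ be geometric. By flatness, the closure of $\Phi(V)$ in $L^2(Y,\nu)$ is stable under multiplication by $\Phi(V)$. It thus contains $\Phi(A)$, and by the Stone--Weierstrass theorem it equals $L^2(Y,\nu)$. The operator $\Delta$ is elliptic, symmetric and non-negative on the compact manifold $Y$, so its spectrum is discrete. Fix $\Lambda>\lambda_0(G)$, and let $\psi_1,\dots,\psi_m$ be an orthonormal basis of the sum of the eigenspaces with eigenvalue below $\Lambda+1$. For smooth $h$,
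$$
(\Lambda+1)\|h\|^2\leq\ip{\Delta h}{h}+(\Lambda+1)\sum_j\ip h{\psi_j}^2.
$$
Choosing $e_j\in V$ with $\Phi(e_j)$ close enough to $\sqrt{\Lambda+1}\,\psi_j$ gives \eqref{P}.
\end{proof}

\subsection{The invariance condition}\label{sec:inv}

Neither flatness nor a unit in the subspaces $U$ and $V$ is needed here or in Section~\ref{sec:spec}. We begin with an elliptic estimate whose proof uses only sums of squares and integration by parts.

\begin{lem}\label{bernstein}
Let $U\subseteq A$ be a submodule, and let $\psi\in U$ satisfy $\Delta\psi=\lambda\psi$. There is $\kappa>0$, depending only on $\lambda$ and the structure constants of $\g$, with the following property. If $q$ is even or $q=1$, and $L\colon U^{2q}\to\RR$ is positive and invariant, then
$$
L((X_I\psi)^{2q})\leq\big((2\kappa)^{|I|}\,|I|!\big)^{2q}L(\psi^{2q})\qquad\text{for all }I.
$$
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of sums of squares of elements of $U$. A product of $q$ elements of $\Sigma$ is a sum of squares of elements of $U^q$, so $L$ is non-negative on it.

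Let $T_k$ be the column vector $(X_I\psi)_{|I|=k}$, and put $s_k:=T_k\cdot T_k\in\Sigma$. We have
$$
[\Delta,X_j]=-\sum_i\big(X_i[X_i,X_j]+[X_i,X_j]X_i\big)=\sum_{l,m}\beta_j^{lm}X_lX_m
$$
for a real $n\times n^2$ matrix $\beta$. Let $c$ be its operator norm. Commuting $\Delta$ past the $k$ letters of $I$ gives $\Delta T_k=\lambda T_k+B_kT_{k+1}$, where $B_k$ is a sum of $k$ matrices of the form $\mathrm{id}\otimes\beta\otimes\mathrm{id}$. Thus $\|B_k\|\leq ck$. By the Leibniz rule,
$$
\Delta s_k=2\lambda s_k+2\,T_k\cdot B_kT_{k+1}-2s_{k+1}.
$$
The real quadratic form $c^2k^2|x|^2+|y|^2-2x\cdot B_ky$ is positive semidefinite, hence a sum of squares of linear forms. This gives the Bochner inequality
\begin{equation}\label{bochner}
\mu s_k-s_{k+1}-\Delta s_k\in\Sigma\qquad\text{whenever }\mu\geq2\lambda+c^2k^2.
\end{equation}

Put $\kappa^2:=1+2|\lambda|+c^2$. Fix $k$, and write $\mu:=\kappa^2(k+1)^2$, $s:=s_k$, $t:=s_{k+1}$. We claim that
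\begin{equation}\label{step}
L(t^q)\leq(4\mu)^qL(s^q).
\end{equation}
For $q=1$ this follows by applying $L$ to \eqref{bochner}. Let $q$ be even, and put $w:=t+2\mu s$ and $y:=4\mu s$. By \eqref{bochner} for $k$ and $k+1$,
$$
\mu(y-w)-\Delta w=(\mu t-\Delta t)+2\mu(\mu s-t-\Delta s)\in\Sigma.
$$
Multiply by $w^{q-1}$ and apply $L$. By invariance,
$$
L(w^{q-1}\Delta w)=(q-1)\sum_iL\big((w^{q/2-1}X_iw)^2\big)\geq0,
$$
and so $L(w^q)\leq L(w^{q-1}y)$. The binary form $(q-1)\xi^q-q\xi^{q-1}\zeta+\zeta^q$ is non-negative on $\RR^2$, hence a sum of squares of forms of degree $q/2$. Substituting $(w,y)$ yields
$$
qL(w^q)\leq qL(w^{q-1}y)\leq(q-1)L(w^q)+L(y^q).
$$
Thus $L(w^q)\leq L(y^q)$. The binomial expansion of $w^q$ gives $L(t^q)\leq L(w^q)$, and \eqref{step} follows.

Finally, $L((X_I\psi)^{2q})\leq L(s_{|I|}^q)$ and $s_0=\psi^2$. Iterating \eqref{step} proves the lemma.
\end{proof}

\begin{cor}\label{analytic}
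Let $U\subseteq A$ be a submodule spanned by derivatives of eigenvectors in $U$, let $q\in\{1,2,4,8,\dots\}$, and let $L\colon U^{4q}\to\RR$ be positive and invariant. Then all elements of $U^q$ are analytic for $\|\cdot\|_4$. In particular, in Theorem~\ref{main} all elements of $V$ are analytic for $\|\cdot\|_4$.
\end{cor}
\begin{proof}
Let $a_1,\dots,a_q$ be derivatives of eigenvectors. By Lemma~\ref{bernstein} there is $C$ with $L((X_Ja_j)^{4q})^{1/(4q)}\leq C^{|J|+1}|J|!$ for all $j$ and $J$. For $|I|=k$, the Leibniz rule and \eqref{holder} give
$$
\|X_I(a_1\cdots a_q)\|_4\leq\sum_{k_1+\dots+k_q=k}\frac{k!}{k_1!\cdots k_q!}\prod_jC^{k_j+1}k_j!\leq(k+1)^qC^{k+q}k!.
$$
These products span $U^q$. For the last claim, take the span of the derivatives of all eigenvectors in $V$. It contains $1$. In case (T) it equals $V$, and in case (F) its powers increase to $A$.
\end{proof}

\noindent
Until the end of Section~\ref{sec:spec} we assume only the following:
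\begin{equation}\label{standing}
\begin{gathered}
V\subseteq A\text{ is a submodule, }L\colon V^4\to\RR\text{ is positive and invariant,}\\
\text{and all elements of $V$ are analytic for }\|\cdot\|_4.
\end{gathered}
\end{equation}
By \eqref{prod} and the Leibniz rule, all elements of $V^2$ are then analytic for $\|\cdot\|$. So Lemma~\ref{integrate} gives a representation $\pi$ of $G$ on the Hausdorff completion $H$ of $V^2$. Let $\cone\subseteq H$ be the closed convex cone generated by $\{v^2:v\in V\}$. Since $\ip{v^2}{w^2}=\|vw\|^2$, we have
\begin{equation}\label{acute}
\ip f{f'}\geq0\qquad\text{for all }f,f'\in\cone.
\end{equation}

\begin{prop}\label{cone}
The cone $\cone$ is invariant under $\pi(G)$.
\end{prop}
\begin{proof}
Let $W$ be the Hausdorff completion of $V$ for $\|\cdot\|_4$. By \eqref{prod}, multiplication extends to a continuous bilinear map $W\times W\to H$. For $w\in W$ we have $w^2\in\cone$ and $\|w^2\|=\|w\|_4^2$.

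Fix $v\in V$ and $X=X_i$. Let $F$ be the span of the $X^jv$ with $j\geq0$, and let $\bar F$ be its closure in $W$. By analyticity there is $r>0$ such that
$$
R_tu:=\sum_{k\geq0}\frac{t^k}{k!}X^ku
$$
converges absolutely in $\bar F$ for $u=v$ and $|t|<r$. Termwise differentiation shows that the same $r$ works for all $u\in F$. By the Cauchy product formula and the Leibniz rule,
\begin{equation}\label{flow}
(R_tu)^2=\sum_{k\geq0}\frac{t^k}{k!}X^k(u^2)=\pi(\exp tX)\,u^2.
\end{equation}
Since $\pi$ is orthogonal, $\|R_tu\|_4=\|u\|_4$. So $R_t$ extends to an isometry of $\bar F$ into itself, and the outer terms of \eqref{flow} agree for all $u\in\bar F$.

Thus $\pi(\exp tX)$ maps $\{u^2:u\in\bar F\}$ into itself for $|t|<r$, and by iteration for all $t\in\RR$. In particular, $\pi(\exp tX)v^2\in\cone$. As $v$ was arbitrary, $\pi(\exp tX_i)$ preserves~$\cone$. The elements $\exp tX_i$ generate $G$.
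\end{proof}

\subsection{The spectral condition}\label{sec:spec}

By Proposition~\ref{cone}, $\pi(\varphi)\cone\subseteq\cone$ whenever $\varphi\geq0$. Together with \eqref{acute}, this turns pointwise inequalities on $G$ into inequalities in $H$.

\begin{prop}\label{harnack}
Let $\lambda$ and $b$ be as in Lemma~\ref{bump}. For $f\in\cone$, the vector $u:=\pi(b)f$ lies in $\cone\cap(H^\infty)^K$ and satisfies
\begin{enumerate}[(i)]
\item $\ip{\Delta u}u\leq\lambda\|u\|^2$;
\item $\|\pi(\varphi)f\|\leq C_\varphi\|u\|$ for each $\varphi\in C_c^\infty(G)$, with $C_\varphi$ independent of $f$.
\end{enumerate}
\end{prop}
\begin{proof}
The first assertion holds because $b$ is non-negative, smooth and left $K$--invariant. Next, $\lambda u-\Delta u=\pi(\lambda b-\Delta b)f\in\cone$. Pairing this vector with $u$ gives~(i).

For (ii), cover the support of $\varphi$ by finitely many left translates of $\{b>0\}$. This gives $g_j\in G$ and $t_j>0$ such that $|\varphi|\leq b':=\sum_jt_j\,b(g_j^{-1}\,\cdot\,)$. Both vectors $\pi(b'\pm\varphi)f$ lie in $\cone$, so their inner product $\|\pi(b')f\|^2-\|\pi(\varphi)f\|^2$ is non-negative. Since $\pi(b')f=\sum_jt_j\pi(g_j)u$, we may take $C_\varphi=\sum_jt_j$.
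\end{proof}

\subsection{The growth condition}\label{sec:growth}

In this subsection and the next, $L$ is as in Theorem~\ref{main} and satisfies \eqref{P}. By Corollary~\ref{analytic}, \eqref{standing} holds. By flatness, $V$ is dense in $H$. So by Lemma~\ref{integrate}(ii), $V$ is dense in $H^\infty$ and \eqref{P} extends to
\begin{equation}\label{P2}
\Lambda\|u\|^2\leq\ip{\Delta u}u+\sum_j\ip u{e_j}^2\qquad\text{for all }u\in(H^\infty)^K.
\end{equation}

\begin{lem}\label{ultra}
For each $\varphi\in C_c^\infty(G)$ there is $C'_\varphi$ such that
$$
\|\pi(\varphi)f\|\leq C'_\varphi\ip f1\qquad\text{for all }f\in\cone.
$$
\end{lem}
\begin{proof}
Choose $\lambda_0(G)<\lambda<\Lambda$, and let $u=\pi(b)f$ be as in Proposition~\ref{harnack}. Since $u\in\cone$, the form $(v,w)\mapsto\ip u{vw}$ on $V$ is positive semidefinite. Hence $\ip u{e_j}^2\leq\ip u1\ip u{e_j^2}$. Also $\ip u1=\ip f1$, because $G$ fixes $1$. Proposition~\ref{harnack}(i) and \eqref{P2} now give
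$$
(\Lambda-\lambda)\|u\|^2\leq\sum_j\ip u{e_j}^2\leq\ip f1\,\|u\|\,\Big\|\sum_je_j^2\Big\|.
$$
So $\|u\|$ is at most a constant times $\ip f1$, and Proposition~\ref{harnack}(ii) applies.
\end{proof}

\begin{prop}\label{bounded}
For each $h\in H^\infty$ there is a unique bounded self-adjoint operator $M_h$ on $H$ with $\ip{M_hv}w=\ip h{vw}$ for $v,w\in V$. Moreover:
\begin{enumerate}[(i)]
\item $M_h1=h$, and $h\mapsto M_h$ is continuous on $H^\infty$ for the operator norm.
\item $\pi(g)M_h\pi(g)^{-1}=M_{\pi(g)h}$ for all $g\in G$.
\item $M_vw=vw$ for $v,w\in V$, and $v\mapsto M_v$ extends to a unital homomorphism $M$ from $A$ to an algebra of bounded self-adjoint operators.
\end{enumerate}
\end{prop}
\begin{proof}
If $h=\pi(\varphi)h'$ and $v\in V$, then Lemma~\ref{ultra} gives
$$
|\ip h{v^2}|=|\ip{h'}{\pi(\varphi^*)v^2}|\leq C'_{\varphi^*}\|h'\|\,\|v\|^2.
$$
By \eqref{DM} and polarization, the symmetric form $\ip h{vw}$ is therefore bounded on the dense subspace $V$ for every $h\in H^\infty$. This defines $M_h$.

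(i) The first claim is immediate. The linear map $h\mapsto M_h$ has closed graph, so it is continuous.

(ii) The trilinear form $\ip{M_hv}w$ is continuous on $(H^\infty)^3$. For $h,v,w\in V$ it equals $L(hvw)$, which is $\g$--invariant. By density the form is $\g$--invariant on $(H^\infty)^3$. It is thus constant along one-parameter subgroups, and hence $G$--invariant.

(iii) For $v,w,z\in V$ we have $\ip{M_vw}z=L(vwz)=\ip{vw}z$. By flatness, $M_vw=vw$. Consequently,
$$
\ip{M_uM_vw}z=\ip{vw}{uz}=L(uvwz)\qquad(u,v,w,z\in V),
$$
so the operators $M_v$ commute. In case (T), the extension exists by the universal property of $S(U)$. In case (F), $M_aM_{a'}$ and $M_{aa'}$ agree on $A$, hence on $H$.
\end{proof}

\subsection{Identification of the support}\label{sec:supp}

Let $\tilde L$, $\nu$ and the compact set $Y=\supp(\nu)$ be as in the first paragraph of the proof of Theorem~\ref{main}.

\begin{prop}\label{support}
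There is a continuous action of $G$ on $Y$ that preserves $\nu$ and makes $Y$ a manifold of the form \eqref{Y}. The map $a\mapsto\hat a|_Y$ is a $(\g,K)$--equivariant homomorphism into $C^\infty(Y)$.
\end{prop}
\begin{proof}
The functions $\hat a$ are dense in $C(Y)$, and $\|M(a)1\|^2=\int\hat a^2\dd\nu$. So $\hat a\mapsto M(a)1$ extends to an isometry of $L^2(Y,\nu)$ onto $H$, by which we identify the two spaces. The operator $M(a)$ becomes multiplication by $\hat a$. As $\nu$ has full support on $Y$, the norm closure of $M(A)$ is $C(Y)$ with the supremum norm.

Since $V$ is dense in $H^\infty$, Proposition~\ref{bounded}(i) shows that $M_h$ lies in this closure for all $h\in H^\infty$. Hence $H^\infty$ is continuously included in $C(Y)$. By Proposition~\ref{bounded}(ii), conjugation by $\pi(g)$ is an automorphism of $C(Y)$. It agrees with $\pi(g)$ on $C(Y)\subseteq H$, because $\pi(g)1=1$. This action is strongly continuous on the generators $V\subseteq H^\infty$, and hence on $C(Y)$. By Gelfand duality, it comes from a continuous action on $Y$ with $(\pi(g)h)(y)=h(g^{-1}y)$. The measure $\nu$ is invariant, because $\int h\dd\nu=\ip h1$.

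Fix $0\leq\varphi\in C_c^\infty(G)$ with integral $1$, and put $S:=(\supp\,\varphi)^{-1}$. Since $\pi(\varphi)$ maps $H$ continuously into $H^\infty$, there is $C>0$ such that
$$
\Big|\int_G\varphi(g)h(g^{-1}y)\dd g\Big|\leq C\|h\|_{L^2(\nu)}\qquad(h\in C(Y),\ y\in Y).
$$
If $h=1$ on the compact set $Sy$, the left side equals $1$. By Urysohn's lemma and the regularity of $\nu$, we get $\nu(Sy)\geq C^{-2}$ for every $y\in Y$.

There is therefore a finite maximal family of pairwise disjoint sets $Sy_1,\dots,Sy_N$. Every $Sy$ meets one of them, so $Y=\bigcup_jS^{-1}Sy_j$. Each of these compact sets lies in a single orbit. Hence there are finitely many orbits, and each is compact and open. A compact orbit of the $\sigma$--compact group $G$ is homeomorphic to the quotient by a stabilizer. This proves \eqref{Y}.

For $v\in V$, the map $g\mapsto\pi(g)v$ is smooth with values in $H^\infty$, hence with values in $C(Y)$. So $\hat v$ is smooth on each orbit, and $v\mapsto\hat v|_Y$ is equivariant. Both properties pass to $A$, which is generated by $V$.
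\end{proof}

\section{Automorphic aspects}\label{sec:auto}

From now on $G$ is semisimple with finite centre. We take the inner product on $\g$ to be a positive multiple of $-B(X,\theta X')$, where $B$ is the Killing form and $\theta$ the Cartan involution. On left $K$--invariant functions, $\Delta$ is then the Laplacian of the symmetric space $K\backslash G$. By Lemma~\ref{bump}, $\lambda_0(G)$ is the bottom of its $L^2$--spectrum.

We use two classical facts. First, by Harish-Chandra's theorems \cite[Chapter~VIII]{Knapp}, the $K$--finite vectors of an irreducible orthogonal representation are analytic and form an irreducible $(\g,K)$--module with finite dimensional $K$--isotypic components. This module is spanned by eigenvectors, since $\Delta$ is symmetric on each component. Second, suppose that $G$ has no compact factors and that $G/\Gamma$ has an invariant probability measure. By Borel's density theorem \cite{Borel}, the Lie algebra of $\Gamma$ is an ideal of $\g$. So $\Gamma$ is discrete if $\g$ acts faithfully on $G/\Gamma$.

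\subsection{The bootstrap equations}

Let $H$ be a countable Hilbert sum of irreducible orthogonal representations of $G$, in which the trivial one occurs exactly once. Let $V$ be the algebraic sum of their spaces of $K$--finite vectors. Choose an orthonormal basis $(\psi_j)_{j\geq0}$ of $V$ consisting of eigenvectors, each lying in a $K$--isotypic component, with $\psi_0$ fixed by $G$. For $X\in\g$ write $X\psi_j=\sum_lX_{jl}\psi_l$, a finite sum. The \emph{bootstrap equations} for real numbers $c_{ijk}$ are
\begin{gather}
c_{ijk}\text{ is symmetric in }i,j,k,\qquad c_{0jk}=\delta_{jk},\label{B1}\\
\sum_l\big(X_{il}c_{ljk}+X_{jl}c_{ilk}+X_{kl}c_{ijl}\big)=0\qquad(X\in\g),\label{B2}\\
\sum_mc_{ijm}c_{klm}=\sum_mc_{ikm}c_{jlm},\label{B3}
\end{gather}
where the series in \eqref{B3} are required to converge. If $H=L^2(G/\Gamma)$ for a cocompact lattice $\Gamma$, the triple products $\int\psi_i\psi_j\psi_k$ solve these equations.

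\begin{thm}\label{boot}
Let $(c_{ijk})$ solve \eqref{B1}--\eqref{B3}. Suppose that, for some $\Lambda>\lambda_0(G)$, only finitely many $K$--invariant $\psi_j$ have eigenvalue below $\Lambda$. Then there are a closed cocompact subgroup $\Gamma$, an invariant probability measure $\nu$ on $G/\Gamma$, and an isomorphism of orthogonal representations $H\cong L^2(G/\Gamma,\nu)$ under which
$$
c_{ijk}=\int_{G/\Gamma}\psi_i\psi_j\psi_k\dd\nu.
$$
If $G$ has no compact factors and $\g$ acts faithfully on $V$, then $\Gamma$ is a lattice. In particular, this is so if $G$ is simple and non-compact and $\dim H>1$.
\end{thm}
\begin{proof}
Convergence in \eqref{B3} with $(k,l)=(i,j)$ shows that $\psi_i\circ\psi_j:=\sum_mc_{ijm}\psi_m$ lies in $H$. This defines a symmetric bilinear map $V\times V\to H$ with $\psi_0\circ v=v$. By \eqref{B1} and \eqref{B3}, the form $\ip{u\circ v}{w\circ z}$ is symmetric in all four arguments.

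Write $V=\RR\psi_0\oplus U$ with $U:=V\cap\psi_0^\perp$, and identify $\psi_0$ with $1\in A:=S(U)$. Then $V^4$ is the fourth symmetric power of $V$, so
$$
L(uvwz):=\ip{u\circ v}{w\circ z}
$$
defines a linear functional on $V^4$ with $L(1)=1$ and $L(\psi_i\psi_j\psi_k)=c_{ijk}$. The linear map $P\colon V^2\to H$ given by $uv\mapsto u\circ v$ satisfies $L(f^2)=\|Pf\|^2$, and it is the identity on the dense subspace $V$. Hence $L$ is positive and flat.

Let $X\in\g$. Equation \eqref{B2} says that
$$
\ip{u\circ v}{Xw}=-\ip{Xu\circ v+u\circ Xv}{w}\qquad(u,v,w\in V).
$$
Since $V$ consists of analytic vectors, the closure $\bar X$ of $X|_V$ is skew-adjoint. So $u\circ v$ lies in the domain of $\bar X$, and $\bar X(u\circ v)=Xu\circ v+u\circ Xv$. The skew-symmetry of $\bar X$ now shows that $L$ is invariant.

Condition \eqref{P} holds if the $e_j$ are the vectors $\sqrt\Lambda\,\psi_j$, where $\psi_j$ is $K$--invariant with eigenvalue below $\Lambda$. By case (T) of Theorem~\ref{main}, $L$ is geometric. The map $\Phi|_V$ extends to an isometry of $H$ onto $L^2(Y,\nu)$. It intertwines the generators $\bar X$, hence the two representations of $G$. As the trivial representation occurs once, $Y$ is a single orbit. The last two assertions follow from Borel's theorem.
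\end{proof}

\noindent
The self-conjugate vectors of a multiplicative representation in the sense of \cite{Adve} give a solution of \eqref{B1}--\eqref{B3}. Discreteness of its spectrum implies the hypothesis of Theorem~\ref{boot} for every $\Lambda$. So Adve's converse theorem holds for all the groups considered here. For $G=\mathrm{SO}_0(d,1)$ with $d\geq2$, every non-trivial solution with discrete spectrum comes from a compact hyperbolic $d$--orbifold.

\subsection{A single generating representation}

Theorem~\ref{boot} involves the whole spectrum at once. Case (F) of Theorem~\ref{main} allows us to start instead from one representation, and to use finitely many moments at a time.

Let $G$ be simple and non-compact. Let $\sigma$ be a non-trivial irreducible orthogonal representation, $U$ its module of $K$--finite vectors, and $0\neq\psi\in U$ an eigenvector. The algebra $A:=S(U)$ has countable dimension. Write it as the union of finite dimensional subspaces $F_1\subseteq F_2\subseteq\cdots$, and consider the following conditions on a linear functional $L\colon A\to\RR$:
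\begin{equation}\tag{$S_N$}\label{SN}
\begin{aligned}
&L(1)=L(\psi^2)=1,\\
&L(X_ia)=0,\quad L(a^2)\geq0&&(a\in F_N,\ 1\leq i\leq n),\\
&\Lambda\big(L(a^2)-L(a)^2\big)\leq L(a\,\Delta a)\quad&&(a\in F_N\cap A^K).
\end{aligned}
\end{equation}
This is a semialgebraic condition on finitely many moments. The last line is not linear in $L$. For a cocompact lattice $\Gamma$, let $\lambda_1(\Gamma)$ be the first positive Laplace eigenvalue of $K\backslash G/\Gamma$.

\begin{thm}\label{finite}
Let $\Lambda>\lambda_0(G)$. There is a cocompact lattice $\Gamma$ such that $\sigma$ occurs in $L^2(G/\Gamma)$ and $\lambda_1(\Gamma)\geq\Lambda$ if and only if \eqref{SN} is solvable for every $N$.
\end{thm}
\begin{proof}
Given $\Gamma$, scale the embedding $U\to C^\infty(G/\Gamma)$ so that $\psi$ has $L^2$--norm $1$. Integration against the invariant probability measure then solves every \eqref{SN}.

Conversely, let $L_N$ solve \eqref{SN}. The main point is to bound the moments of $L_N$ uniformly in $N$. Let $q\in\{1,2,4,8,\dots\}$. Each instance of \eqref{holder} and of Lemma~\ref{bernstein} uses positivity and invariance only on a finite dimensional subspace, so it holds for $L_N$ when $N$ is large. The derivatives of $\psi$ span $U$, by irreducibility. Hence for each $a\in U^{2q}$ there is $C_a$ with
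\begin{equation}\label{dom}
|L_N(a)|\leq C_aL_N(\psi^{2q})\qquad\text{for all large }N.
\end{equation}

We show by induction that $(L_N(\psi^{2q}))_N$ is bounded. This is clear for $q=1$. Suppose that it holds for $q$, but that $\theta_N:=L_N(\psi^{4q})\to\infty$ along a subsequence. By \eqref{dom} and a diagonal argument, $L_N/\theta_N$ converges on $U^{4q}$ along a further subsequence. The limit $L'$ is positive and invariant, and $L'(\psi^{4q})=1$. For $a\in U^{2q}$ the numbers $L_N(a)$ are bounded, so
\begin{equation}\label{P3}
\Lambda L'(a^2)\leq L'(a\,\Delta a)\qquad\text{for all }a\in(U^{2q})^K.
\end{equation}
By Corollary~\ref{analytic}, \eqref{standing} holds for $U^q$ and $L'$. Let $H$, $\pi$ and $\cone$ be the associated objects. By Lemma~\ref{integrate}(ii), \eqref{P3} extends to $(H^\infty)^K$. Apply Proposition~\ref{harnack} with $\lambda_0(G)<\lambda<\Lambda$ and $f:=(\psi^q)^2\in\cone$. Part (i) and \eqref{P3} force $u=0$. Part (ii) then gives $\pi(\varphi)f=0$ for all $\varphi$, so $f=0$ in $H$. This contradicts $\|f\|^2=L'(\psi^{4q})=1$ and completes the induction.

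By \eqref{dom}, and by \eqref{holder} applied to $\RR\oplus U$, the sequence $(L_N(a))_N$ is now bounded for every $a\in A$. A subsequence converges to a functional $L$ that solves all the systems \eqref{SN}. Case (F) of Theorem~\ref{main} applies with $m=1$ and $e_1=\sqrt\Lambda$, so $L$ is geometric. Inequality \eqref{P2} becomes
$$
\Lambda\big(\|h\|^2-\ip h1^2\big)\leq\ip{\Delta h}h\qquad(h\in C^\infty(Y)^K).
$$
Taking for $h$ the indicator function of an orbit shows that $Y$ is a single orbit $G/\Gamma$.

The map $\Phi|_U$ is non-zero, because $L(\psi^2)=1$. An invariant symmetric form on $U$ is given by a symmetric intertwiner. This has a real eigenvalue on some isotypic component and is therefore scalar. So $\Phi|_U$ is a positive multiple of an isometry, and $\sigma$ embeds into $L^2(G/\Gamma)$. In particular, the simple Lie algebra $\g$ acts faithfully, and $\Gamma$ is a lattice. The last displayed inequality gives $\lambda_1(\Gamma)\geq\Lambda$.
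\end{proof}

\noindent
Thus, if $\Lambda>\lambda_0(G)$ and $\lambda_1(\Gamma)<\Lambda$ for all compact quotients that carry $\sigma$, then this bound follows from finitely many moments of a single automorphic form and its derivatives. For the particular bounds obtained from fourth moments in \cite{Bon,KMP}, Radcliffe \cite{Rad} has given numerical evidence that they are not attained.

\subsection{The threshold}

We finally show that $\Lambda>\lambda_0(G)$ cannot be weakened to $\Lambda\geq\lambda_0(G)$ in Theorem~\ref{main}, even if one only asks for some representing measure.

\begin{exmp}\label{sharp}
Suppose that $G$ has a square integrable irreducible orthogonal representation $\sigma$, as $\PSL_2(\RR)$ does. Fix a vector $v_0\neq0$, and put $f_v(g):=\ip v{\sigma(g)v_0}$ for $K$--finite $v$. These functions generate a non-unital algebra $E$ of bounded functions. It is a $(\g,K)$--module of smooth vectors in $L^2(G)$.

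The Motzkin form $p(x,y,z):=x^4y^2+x^2y^4+z^6-3x^2y^2z^2$ is non-negative, but $p(x,y,1)$ is not a sum of squares. The cone of sums of squares is closed in the finest locally convex topology \cite{BCJ,Sch}. So there is a positive functional $\ell$ on $\RR[x,y]$ with $\ell(p(x,y,1))<0$.

Put $R:=E\otimes\RR[x,y]$, with trivial action on the second factor. For $\varepsilon>0$, define the positive invariant functional $\tau$ on $R^2$ by $\tau(\varphi\otimes P):=\varepsilon\,\ell(P)\int\varphi\dd g$. Write $[r]$ for $r\in R$ viewed as a generator of $S(R)$, and set $L(1):=1$ and
\begin{equation}\label{poisson}
L([r_1]\cdots[r_k]):=\sum_{\mathcal P}\prod_{J\in\mathcal P}\tau\Big(\prod_{j\in J}r_j\Big),
\end{equation}
where $\mathcal P$ runs over the partitions of $\{1,\dots,k\}$ without singletons. This functional is invariant.

Formula \eqref{poisson} is the moment formula of a compensated Poisson process, and it has the usual Fock space realization \cite{HP}. On the algebraic symmetric Fock space over $R$, with the form $\tau(rr')$, let $[r]$ act as the sum of the creation operator, the annihilation operator, and the derivation that extends $r'\mapsto rr'$. These operators are symmetric and commute, and $L(a)=\ip{a\Omega}\Omega$ for the vacuum $\Omega$. Hence $L(a^2)=\|a\Omega\|^2\geq0$.

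The map $a\mapsto a\Omega$ is equivariant. For $k\geq1$, the $k$--particle space maps isometrically into the smooth vectors of a multiple of $L^2(G^k)$. Under diagonal left translation, $L^2(G^k)$ is a multiple of $L^2(G)$. So $\Delta\geq\lambda_0(G)$ on the orthogonal complement of $\Omega$, that is,
$$
\lambda_0(G)\big(L(a^2)-L(a)^2\big)\leq L(a\,\Delta a)\qquad\text{for all }a\in S(R).
$$

Let $A$ be the subalgebra generated by all $[f_v\otimes x]$, $[f_v\otimes y]$ and $[f_v\otimes1]$. It is of type (F), and $L|_A$ satisfies \eqref{P} with $\Lambda=\lambda_0(G)$. For $f=f_v\neq0$, \eqref{poisson} gives
$$
L\big(p([f\otimes x],[f\otimes y],[f\otimes1])\big)=\varepsilon\,\ell(p(x,y,1))\int f^6\dd g+O(\varepsilon^2).
$$
This is negative for small $\varepsilon$, although the argument of $L$ is non-negative on $X(A)$. So $L|_A$ has no representing measure.
\end{exmp}

\end{document}
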